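\documentclass{article}
\usepackage{amsmath,amssymb}

\begin{document}

\title{K\"ahler-Einstein metrics on Fano complete intersections of large index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newcommand{\bC}{{\bf C}}
\newcommand{\bQ}{{\bf Q}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bK}{{\bf K}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cB}{{\cal B}}
\newcommand{\ord}{\operatorname{ord}}

\section{Introduction}

Chen, Donaldson and Sun \cite{CDS} proved that a K-stable Fano manifold carries a K\"ahler-Einstein metric (see also Tian \cite{T}). Their limit theory turns a failure of the continuity method into an algebraic degeneration. It leaves open the question of which manifolds have such a degeneration. This paper addresses that question for complete intersections.

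Let $X\subset\bP^{n+c}$ be a smooth complete intersection of dimension $n$, defined by forms $F_{1},\dots,F_{c}$ of degrees $2\leq d_{1}\leq\dots\leq d_{c}=d$. Put
$$ e=\sum_{j}(d_{j}-1),\qquad r=n+1-e, $$
so that $K_{X}^{-1}=\cO(r)$. If $e\leq 1$ then $X$ is a projective space or a quadric. In all other cases with $r>0$ it is conjectured that $X$ is K-stable; see \cite{CDD}, and \cite[Problem 6]{XZ} for hypersurfaces.

Campo, DeVleming and Duarte Guerreiro \cite{CDD} proved this for the general member of each family. Much less is known about {\it every} smooth member when $c\geq 2$. There are results for intersections of two quadrics \cite{AGP}, for threefolds \cite{AZ2} and for $r=1$, $n\geq 10c$ \cite{Z}; see \cite{Hu} for a further class. For hypersurfaces, the cases $r\leq 2$ and $n\geq r^{3}$ are treated in \cite{F2,AZ1,AZ2}, cubics are covered by \cite{SS} together with \cite{O}, and quartics are the subject of \cite{LX}. Our main result applies to every multidegree and makes no assumption of generality or symmetry.

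\begin{thm}
There is an absolute constant $C$ with the following property. If $e\geq 2$ and $n\geq e^{C}$ then every smooth complete intersection $X$ as above is K-stable. In particular it admits a K\"ahler-Einstein metric.
\end{thm}

So for each multidegree the conjecture holds in all but finitely many dimensions. There is also a consequence which does not mention complete intersections.

\begin{thm}
There is an absolute constant $C$ such that every smooth connected subvariety of a complex projective space, of degree $D$ and dimension $n\geq D^{C}$, admits a K\"ahler-Einstein metric of positive Ricci curvature.
\end{thm}

The constant $C$ can be computed from the proof, and we have not tried to make it small. We do not settle the conjecture in the remaining range $e\leq n<e^{C}$.

We use the valuative form of K-stability. Write $R_{m}=H^{0}(X,\cO(m))$.

\begin{defn}
Let $E$ be a prime divisor on a smooth birational model $X'\rightarrow X$. Its log discrepancy is $A=1+\ord_{E}K_{X'/X}$. Let $W_{m}$ be the largest value of $\sum\ord_{E}s_{i}$ over all bases $s_{i}$ of $R_{m}$, and put $S=\lim W_{m}/(m\dim R_{m})$.
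\end{defn}

By the criterion of Fujita \cite{F1} and Li \cite{Li}, $X$ is K-stable if $rS<A$ for all $E$. (See \cite{BJ} for this description of $S$.) Equivalently, we have to prove that
\begin{equation}\label{goal} (n+1)S-A<\frac{eA}{r}. \end{equation}

The strategy is as follows. We regard the generic point of $X$ as a point $p$ over a valued field, and bound $W_{m}$ by the order of a Wronskian at $p$. In (2.2) the Wronskian is estimated in terms of the Taylor coefficients $f_{jk}$ of the equations along the tangent space at $p$. In (2.3) we show that it can only be small if these forms are close to short sums of products. Smoothness limits this possibility for the forms of top degree (2.4), and in (2.5) we transfer the information to lower degrees by differentiating with respect to $p$. The outcome is (\ref{goal}) up to a relative error of order $1/n$. This is not yet enough, because (\ref{goal}) can itself be as tight as that. Section 3 removes the error by analysing the case of near equality.

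Several ingredients have precedents. Wronskians are used in this way in Diophantine approximation over function fields \cite{BM}. The $f_{jk}$ are the forms behind Pukhlikov's hypertangent divisors \cite{P}. Measuring a form by the number of products needed to write it goes back to Schmidt \cite{Sch} and Ananyan-Hochster \cite{AH}, and derivations are used to study this notion in \cite{ESS}. The inequalities in (2.4) are variants of those of Mumford \cite{M} and Benoist \cite{B}. Step 3 of (3.2) is a quantitative form of a prolongation argument from projective differential geometry \cite{GH}.

\section{Wronskians at the generic point}

\subsection{Preliminaries}

Fix $E$. Throughout, $e\geq2$ and $n$ exceeds a large fixed power of $e$. Note that $c\leq e$ and $d\leq e+1$.

Let $\bK$ be an algebraic closure of $\bC(X)$ and let $\ord$ be an extension of $\ord_{E}$ to $\bK$, with valuation ring $\cO$. For $s\in\bQ$ we write $\tau^{s}$ for an element of order $s$. The order of a vector, polynomial or power series is the infimum of the orders of its coefficients. A vector is {\it primitive} if it has order $0$, and $[s]$ denotes an unspecified polynomial of order at least $s$. A {\it lattice} is the $\cO$-span of a basis of a $\bK$-vector space. Any two lattices can be simultaneously diagonalised.

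Call a derivation $\delta$ {\it bounded} if $\ord\delta x\geq\ord x$ for all $x$. We use three general facts.
\begin{itemize}
\item A bounded derivation of a discretely valued field of residue characteristic zero remains bounded on the algebraic closure. Indeed, after completion a finite extension consists of an unramified extension followed by extraction of a root of a uniformiser, and the assertion is clear for both.
\item Commuting bounded derivations $\partial_{i}$ define Taylor series $x(u)=\sum\partial^{\alpha}x\,u^{\alpha}/\alpha!$. The map $x\mapsto x(u)$ is a ring homomorphism which preserves orders.
\item A {\it generic vector} is one whose entries are new indeterminates. We give the enlarged field the Gauss valuation and take its algebraic closure $\bK'$. The partial derivatives in the new indeterminates are bounded on $\bK'$, by the first item. By Robinson's theorem on algebraically closed valued fields \cite{Rob}, a first-order statement with parameters in $\bK$ holds in $\bK'$ if and only if it holds in $\bK$. We pass between the two fields in this way without further comment.
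\end{itemize}

Take local co-ordinates $\zeta_{1},\dots,\zeta_{n}$ on $X'$ at a general point of $E=\{\zeta_{1}=0\}$. Then $\partial_{1}=\zeta_{1}\partial/\partial\zeta_{1}$ and $\partial_{i}=\partial/\partial\zeta_{i}$ for $i>1$ are commuting bounded derivations of $\bK$. Choose homogeneous co-ordinates with $\ord_{E}x_{0}=0$ and let
$$ p=(1,x_{1}/x_{0},\dots,x_{n+c}/x_{0})\in\cO^{n+c+1}. $$
Let $T\subset\cO^{n+c+1}$ be the common kernel of $x_{0}$ and the $dF_{j}(p)$. These covectors are independent over the residue field, since $X$ is smooth. The vectors $\partial_{i}p$ span a lattice $B\subset T$. There is a basis $v_{1},\dots,v_{n}$ of $T$ such that
\begin{equation}\label{rho} B=\bigoplus\cO\,\tau^{\rho_{i}}v_{i},\qquad 0\leq\rho_{1}\leq\dots\leq\rho_{n},\qquad\sum\rho_{i}=A. \end{equation}
The last identity is the Jacobian formula for the discrepancy.

We identify $B$ with $\cO^{n}$ using the basis $\partial_{i}p$. Define forms $f_{jk}$ of degree $k$ by
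$$ F_{j}\Big(p+\sum u_{i}\partial_{i}p\Big)=\sum_{k=2}^{d_{j}}f_{jk}(u). $$
There are $e$ of them. Put $f_{jk}=0$ for $k>d_{j}$, and $f_{\xi k}=\sum\xi_{j}f_{jk}$ for $\xi\in\bK^{c}$. Choose vectors $n_{1},\dots,n_{c}$ in $\{x_{0}=0\}$ dual to the $dF_{j}(p)$. Since $F_{j}(p(u))=0$, the quadratic part of the Taylor series $p(u)$ has the form
\begin{equation}\label{p2} p_{2}(u)=\sum_{i}\Gamma^{i}(u)\,\partial_{i}p-\sum_{j}f_{j2}(u)\,n_{j} \end{equation}
for quadratic forms $\Gamma^{i}$. For $\lambda\in\bK^{n}$ we write $\Gamma^{\lambda}=\sum\lambda_{i}\Gamma^{i}$.

For $s\in R_{m}$ the series $s(p(u))$ has order $\ord_{E}s$. This remains true after an invertible substitution in $u$ with integral coefficients, and we allow such substitutions in (2.2) and (2.3). A linear substitution changes the basis of $B$. The substitution $u_{1}\mapsto u_{1}+q(u)$, with $q$ quadratic, adds $q$ to $\Gamma^{1}$.

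\subsection{The basic inequality}

Let $0\leq\kappa\leq 2e+2$ and $b=e+\kappa$.

\begin{defn}
Restrict the forms $f_{jk}$, $2\leq k\leq d_j$, and $-\Gamma^{1},\dots,-\Gamma^{\kappa}$ to $\{u_{1}=\dots=u_{\kappa}=0\}$. Apply to the forms of each degree a matrix of determinant $\pm1$. The resulting list $\phi_{1},\dots,\phi_{b}$, arranged with degrees $k_{1}\leq\dots\leq k_{b}$, is called a $\kappa$-system.
\end{defn}

Fix a $\kappa$-system, over $\bK$ or $\bK'$. Let $w_{1},\dots,w_{b}$ be $b$ of the variables $u_{\kappa+1},\dots,u_{n}$, and write $\phi_{a}(w)$ for the result of setting the other variables to zero. Suppose that for each $a$ the resultant ${\rm Res}_{a}$ of $\phi_{1}(w),\dots,\phi_{a}(w)$ on $\{w_{a+1}=\dots=w_{b}=0\}$ is non-zero. Let $h_{a}$ be the mean value of $\ord\phi_{a}(w)$ over the $k_{1}\cdots k_{a-1}$ solutions, counted with multiplicity, of
\begin{equation}\label{pts} \phi_{1}(w)=\dots=\phi_{a-1}(w)=0,\qquad w_{a}=1,\qquad w_{a+1}=\dots=w_{b}=0. \end{equation}
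The Poisson product formula for resultants \cite{GKZ} gives
\begin{equation}\label{poisson} \frac{\ord{\rm Res}_{b}}{k_{1}\cdots k_{b}}=\sum_{a}\frac{h_{a}}{k_{a}}. \end{equation}

\begin{prop}
In this situation
$$ (n+1)S-A\leq\sum_{a}\frac{h_{a}}{k_{a}(k_{a}-1)}. $$
\end{prop}

In this subsection implied constants may depend on all the fixed data. Let $Q$ be a set of monomials giving a basis of $\bK[w]/(\phi_{1}(w),\dots,\phi_{b}(w))$. The products $\phi(w)^{\alpha}q$, for $q\in Q$, form a basis of $\bK[w]$. Orders of exterior products are computed using the monomial basis.

\begin{lem}
Fix real numbers $\lambda_{1}\geq\dots\geq\lambda_{b}$. For $J\geq1$ and $y\in\bR$ let $\cS$ be the set of elements $\phi^{\alpha}q$ of degree at most $J$ with $\sum\lambda_{a}k_{a}\alpha_{a}\geq y$. Then, uniformly in $y$,
$$ \ord\bigwedge\cS\leq\sum_{\phi^{\alpha}q\in\cS}\alpha\cdot h+O(J^{b}). $$
\end{lem}

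We argue by induction on $b$, the case $b=0$ being trivial. In degrees up to $J$, the matrix relating our basis to the monomials and its inverse both have order at least $-O(J)$. So adding or removing one basis element changes each side of the inequality by $O(J)$. Replace the condition defining $\cS$ by
$$ \sum_{a<b}(\lambda_{a}-\lambda_{b})k_{a}\alpha_{a}\geq y-\lambda_{b}\deg(\phi^{\alpha}q). $$
This affects only $O(J^{b-1})$ elements, so it is harmless.

Different degrees contribute independently, so fix a degree $j\leq J$. The condition now involves only $\alpha'=(\alpha_{1},\dots,\alpha_{b-1})$, and it is preserved when $\alpha'$ increases. Thus the elements in question span the degree $j$ part of an ideal generated by monomials in $\phi_{1},\dots,\phi_{b-1}$.

The ring $\bK[w]/(\phi_{1},\dots,\phi_{b-1})$ has two bases, $\{\phi_{b}^{i}q\}$ and $\{w_{b}^{i}q'\}$, where $q'$ runs over the analogue of $Q$ in $b-1$ variables. In large degree, multiplication by $\phi_{b}/w_{b}^{k_{b}}$ has determinant of order $k_{1}\cdots k_{b-1}h_{b}$. So in each degree the determinant expressing the first basis in terms of the second has order $\sum ih_{b}+O(1)$, the sum running over the elements $\phi_{b}^{i}q$ of that degree. On our ideal, the passage from the $\phi^{\alpha}q$ to the $\phi^{\alpha'}w_{b}^{i}q'$ is block triangular, with $O(J^{b-1})$ diagonal blocks of this kind. It therefore contributes $\sum\alpha_{b}h_{b}+O(J^{b-1})$.

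Finally, the order of $\bigwedge\phi^{\alpha'}w_{b}^{i}q'$ is at most that of its component of lowest degree in $w_{b}$. This component is obtained by setting $w_{b}=0$ in $\phi^{\alpha'}$, and the inductive hypothesis applies to it. Summing over $j$ proves the Lemma.

\medskip

The proof of Proposition 1 has three steps. Write $M=m\dim R_{m}/(n+1)$, so that $W_{m}/M\rightarrow(n+1)S$.

\medskip

{\bf Step 1} We choose a new presentation of the homogeneous co-ordinate ring. Let $x_{0},z_{i},y_{j}$ be the linear forms dual to the basis $p,\partial_{i}p,n_{j}$. By (\ref{rho}) the determinant of this basis has order $A$. Write
$$ F_{j}=x_{0}^{d_{j}-1}y_{j}+\sum_{k\geq2}x_{0}^{d_{j}-k}F_{jk}(z,y), $$
so that $F_{jk}(z,0)=f_{jk}(z)$. Put $g_{j2}=y_{j}$ and $g_{j,d_{j}+1}=0$. Introduce new variables $g_{jk}$ of degree $k-1$, for $3\leq k\leq d_{j}$, and $\omega_{1},\dots,\omega_{\kappa}$ of degree $2$. Impose the $b$ relations
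$$ x_{0}g_{jk}+F_{jk}(z,y)-g_{j,k+1},\qquad x_{0}z_{i}-\Gamma^{i}(0,\dots,0,z_{\kappa+1},\dots,z_{n})-\omega_{i}\quad(i\leq\kappa). $$
Eliminating the new variables recovers the $F_{j}$.

Apply the matrices of Definition 2 both to these relations and to the variables $g_{jk},z_{1},\dots,z_{\kappa}$. Call the resulting variables $g_{1},\dots,g_{b}$, so $g_{a}$ has degree $k_{a}-1$. We also write $w_{a}$ for the co-ordinate $z_{i}$ corresponding to the variable $w_{a}=u_{i}$. Apart from the $w_{a}$ there are $n+1$ variables, which we call {\it free}. They are $x_{0}$, the $g_{a}$, the $\omega_{i}$ and the remaining $z_{i}$.

\medskip

{\bf Step 2} A presentation by a regular sequence determines a generator of $\det R_{m}$, up to sign, through the Koszul complex and its monomial bases. Let $\epsilon_{m}$ be the generator given by the original presentation over $\bC$. The linear change of co-ordinates multiplies it by a scalar of order $-AM+O(m^{n})$. The other operations in Step 1 leave it unchanged. Indeed they are composed of unimodular and unipotent changes of variables and relations, and the addition of a variable together with the relation setting it to zero.

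Modulo the free variables the relations become the regular sequence $\phi_{a}(w)$. Hence $R_{m}\otimes\bK$ has a basis $\cB_{m}$ consisting of the products of degree $m$ of an element of $Q$ and a monomial in the free variables. Filter the Koszul complex by powers of the ideal of the free variables. The associated graded complex is a sum of homogeneous pieces of the Koszul complex of the $\phi_{a}(w)$, one for each free monomial of degree at most $m$. There are $M/(k_{1}\cdots k_{b})+O(m^{n})$ such monomials. All but $O(m^{n})$ of the pieces are exact and have determinant ${\rm Res}_{b}$, by Cayley's formula \cite{GKZ}. The others belong to a fixed finite list. Using (\ref{poisson}), we obtain $\bigwedge\cB_{m}=\theta_{m}\epsilon_{m}$ with
$$ \ord\theta_{m}=M\Big(\sum_{a}\frac{h_{a}}{k_{a}}-A\Big)+O(m^{n}). $$

{\bf Step 3} Substitute $p(u)$ into the elements of $R_{m}\otimes\bK$. Choosing a $\bC$-basis which realises $W_{m}$, we see that the image of $\epsilon_{m}$ has order at least $W_{m}$.

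Give the $w_{a}$ weight $1$, the variables $u_{1},\dots,u_{\kappa}$ weight $5/2$, and the other $u_{i}$ weight $5/4$. Then $x_{0}$ becomes $1$. The term of lowest weight in $z_{i}$ is $u_{i}$ for $i>\kappa$, and that in $\omega_{i}$ is $u_{i}$. Reading the relations in decreasing order of $k$ shows that the term of lowest weight in $g_{a}$ is $-\phi_{a}(w)$.

So, up to sign, the lowest terms of the elements of $\cB_{m}$ are obtained as follows. We take a monomial in the $n-b$ variables $u_{i}$ other than the $w_{a}$, which comes from a monomial of some degree $m-J$. We multiply it by the elements $\phi(w)^{\alpha}q$ with $\sum(k_{a}-1)\alpha_{a}+\deg q\leq J$. These products are linearly independent. Up to $O(m^{b-1})$ elements, each such set of $\phi^{\alpha}q$ is of the kind in Lemma 1, with $\lambda_{a}=k_{a}^{-1}-1$. The sum of $\alpha_{a}$ over $\cB_{m}$ is $M/(k_{a}-1)+O(m^{n})$. Taking the component of lowest weight in the image of $\bigwedge\cB_{m}$, we get
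$$ W_{m}+\ord\theta_{m}\leq M\sum_{a}\frac{h_{a}}{k_{a}-1}+O(m^{n}). $$
Dividing by $M$ and letting $m\rightarrow\infty$ proves Proposition 1.

\subsection{Strength}

\begin{defn}
A form has strength at most $L$ if it is a sum of $L$ products of two forms of positive degree. For a form $\phi$, let $\ord_{L}\phi$ be the supremum of $\ord(\phi-\psi)$ over forms $\psi$ of the same degree and of strength at most $L$. For a list $\Phi$ of forms of one degree, let $\Lambda_{L}(\Phi)$ be the supremum of $\sum\ord_{L}\phi_{a}$ over all lists $(\phi_{a})$ obtained from $\Phi$ by a matrix of determinant $1$.
\end{defn}

Thus $\Lambda_{0}(\Phi)=\ord\bigwedge\Phi$. If $\phi'$ is the restriction of $\phi$ to a direct summand of $\cO^{n}$ of corank $\kappa$ then $\ord_{L}\phi'\leq\ord_{L+\kappa}\phi$. We will also use the following reformulation, in which $\Phi$ has $N$ members and $\xi\cdot\Phi$ denotes a linear combination of them.
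\begin{itemize}
\item If $\Lambda_{L}(\Phi)>s$, there is a lattice ${\cal M}\subset\bK^{N}$ with $\ord\det{\cal M}<-s$ such that $\ord_{NL}(\xi\cdot\Phi)\geq0$ for all $\xi\in{\cal M}$.
\item If $\ord_{L}(\xi\cdot\Phi)\geq 0$ on a lattice ${\cal M}$, then $\Lambda_{L}(\Phi)\geq-\ord\det{\cal M}$.
\end{itemize}

Set $K=2(3e+2)(e+1)$, so that $K\geq 2bd$.

\begin{prop}
Let $\phi_{1},\dots,\phi_{b}$ be a $\kappa$-system. Suppose that $s_{a}$ are real numbers such that $\ord_{K}(\phi_{a}+\psi)\leq s_{a}$ whenever $\psi$ is a linear combination of the other members of degree $k_{a}$. Then
$$ (n+1)S-A\leq\sum_{a}\frac{s_{a}}{k_{a}(k_{a}-1)}-\frac{1}{2}\max_{k_{a}=2}\,(s_{a}-\ord\phi_{a}). $$
\end{prop}

We may assume that the maximum is attained at $a=1$. Take generic vectors $Y_{1},\dots,Y_{b}$ in $\{u_{1}=\dots=u_{\kappa}=0\}$. They are part of an integral basis, and we let $w_{a}$ be the corresponding co-ordinates. Then $h_{1}=\ord\phi_{1}$. By Proposition 1 it suffices to show, by induction on $a$, that $\ord\phi_{a}\leq s_{a}$ at every solution of (\ref{pts}). This also shows that ${\rm Res}_{a}\neq0$.

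The solutions have integral co-ordinates. Indeed, $GL_{a}(\bC)$ acts on $Y_{1},\dots,Y_{a}$ preserving the Gauss valuation. If the reduction of a solution, as a point of $\bP^{a-1}$, lay on $\{w_{a}=0\}$, then every hyperplane defined over $\bC$ would contain the reduction of some solution. This is impossible for a finite set.

Let $z=Y_{a}+\sum_{i<a}w_{i}Y_{i}$ be a solution. Choose $(\xi_{1},\dots,\xi_{a})\neq0$ so that the covector $\gamma=\sum\xi_{i}\,d\phi_{i}(z)$ vanishes on $Y_{1},\dots,Y_{a-1}$. Let $\delta_{\mu}$ be differentiation with respect to the $\mu$-th entry of $Y_{a}$. Modulo $Y_{1},\dots,Y_{a-1}$, the vector $\delta_{\mu}z$ is the $\mu$-th basis vector. Since $\phi_{i}(z)=0$ for $i<a$, we have
$$ \gamma_{\mu}=\gamma(\delta_{\mu}z)=\xi_{a}\,\delta_{\mu}(\phi_{a}(z)). $$
So $\ord\gamma\geq\ord\xi_{a}+\ord\phi_{a}(z)$. Form Taylor series with respect to the $\delta_{\mu}$, in variables $\vartheta$. The same lower bound then holds for the order of
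$$ \sum_{\mu}\gamma_{\mu}(\vartheta)\vartheta_{\mu}=\sum_{i}\xi_{i}(\vartheta)\;d\phi_{i}\Big(z+\vartheta+\sum_{l<a}(w_{l}(\vartheta)-w_{l})Y_{l}\Big)\cdot\vartheta. $$
Let $k$ be the largest degree $k_{i}$ with $\xi_{i}\neq0$. Consider the homogeneous components of the $\xi_{i}(\vartheta)$ and $w_{l}(\vartheta)$ of degrees $1,\dots,k-1$. There are at most $K$ of them. Modulo the ideal they generate, the degree $k$ part of the displayed series is $k\sum_{k_{i}=k}\xi_{i}\phi_{i}(\vartheta)$. Hence
$$ \ord_{K}\Big(\sum_{k_{i}=k}\xi_{i}\phi_{i}\Big)\geq\ord\xi_{a}+\ord\phi_{a}(z). $$
The left side is finite by hypothesis, so $\xi_{a}\neq0$. Taking $\xi_{a}=1$ gives $\ord\phi_{a}(z)\leq s_{a}$, which proves the Proposition.

\medskip

Let $\Phi_{k}$ be the list of members of degree $k$ of a $\kappa$-system, and suppose that all $\Lambda_{K}(\Phi_{k})$ are finite. Choose the system so that each of these suprema is attained to within $\varepsilon$. The hypothesis of Proposition 2 then holds with $s_{a}=\ord_{K}\phi_{a}+\varepsilon$, since replacing $\phi_{a}$ by $\phi_{a}+\psi$ is a unimodular change. Bounding the maximum below by the mean and letting $\varepsilon\rightarrow0$, we get
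\begin{equation}\label{main} (n+1)S-A\leq\sum_{k}\frac{\Lambda_{K}(\Phi_{k})}{k(k-1)}-\frac{\Lambda_{K}(\Phi_{2})-\Lambda_{0}(\Phi_{2})}{2(c+\kappa)}. \end{equation}

\subsection{Consequences of smoothness}

\begin{lem}
Let $\xi$ be a primitive vector supported on the equations of a single degree $\ell$. If $k,l\leq n$ and $k+l\geq n+2L+2c+2$ then
$$ \ord_{L}f_{\xi\ell}\leq(\ell-1)\rho_{k}+\rho_{l}. $$
\end{lem}

The form $f_{\xi\ell}$ is the restriction of $F_{\xi}=\sum\xi_{j}F_{j}$ to $T\otimes\bK$. Suppose that it equals $\sum_{i\leq L}G_{i}H_{i}+[s]$. Extend $v_{1},\dots,v_{l}$ to a basis of $\cO^{n+c+1}$. We ask for a vector $z$ in the span of $v_{1},\dots,v_{k}$ at which all $G_{i},H_{i},F_{j}$ vanish, and such that $dF_{\xi}(z)$ vanishes on the $n-l+c+1$ added basis vectors. These are fewer than $k$ homogeneous equations, so there is a solution which is primitive in $T$. As $X$ is smooth, $dF_{\xi}(z)$ is primitive. So it takes a unit value on some $v_{i}$ with $i\leq l$. Both $\tau^{\rho_{k}}z$ and $\tau^{\rho_{l}}v_{i}$ lie in $B$. Differentiating $f_{\xi\ell}$ at the first vector along the second gives $s\leq(\ell-1)\rho_{k}+\rho_{l}$, as required.

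\medskip

A bar will denote reduction to the residue field.

\begin{lem}
Let $Z\subset\bar{X}$ be a closed subvariety and $I\subset\{1,\dots,c\}$ a non-empty set. Suppose that at each point of $Z$ the covectors $d\bar{F}_{j}$, $j\in I$, vanish on $\bar{p},\bar{v}_{1},\dots,\bar{v}_{l}$. Then $\dim Z\leq n-l+c-|I|$.
\end{lem}

The derivatives in the remaining directions form an $|I|\times(n-l+c)$ matrix whose rows are homogeneous of positive degree. On the affine cone over $Z$ its rank drops at the vertex, hence on a set of codimension at most $n-l+c-|I|+1$ \cite{EN}. By smoothness this set is the vertex alone, and the Lemma follows.

\medskip

We now fix some constants, each bounded by a power of $e$:
\begin{gather*}
\kappa_{0}=2e+2,\qquad K_{1}=(c+\kappa_{0})(K+\kappa_{0}),\qquad K_{2}=2K_{1}+\kappa_{0}+c,\\
K_{3}=dcK_{1}+d^{2}(K_{2}+c),\qquad K_{4}=2K_{3}+2c+2.
\end{gather*}
Let $t\geq 0$ be the supremum of $\ell^{-1}\ord_{K_{3}}f_{\xi\ell}$ over all $\ell$ and $\xi$ as in Lemma 2. Adding the inequality of that Lemma to the one with $k,l$ interchanged gives
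\begin{equation}\label{crude} \rho_{k}+\rho_{l}\geq2t\qquad\mbox{if }k+l\geq n+K_{4}. \end{equation}
Summing over $k+l=n+K_{4}$, we obtain
\begin{equation}\label{tA} (n-K_{4})\,t\leq A. \end{equation}

\subsection{Moving the base point}

The derivative of $f_{jk}$ with respect to $p$ is essentially $f_{j,k+1}$, with an error governed by $\Gamma$. We measure this error as follows. Let $\nu$ be the infimum of the numbers $\mu\geq0$ for which there is an ideal ${\cal I}$ such that
\begin{itemize}
\item ${\cal I}$ is generated by at most $K_{2}$ linear and quadratic forms, including the $f_{j2}$;
\item each $\Gamma^{i}$ is congruent modulo ${\cal I}$ to a quadratic form $\tilde{\Gamma}^{i}$ of order at least $-\mu$.
\end{itemize}

\begin{lem}
For $2\leq k\leq\ell\leq d$ and $\xi\in\bK^{c}$ we have
$$ \ord_{K_{3}}f_{\xi\ell}\geq\ord_{cK_{1}}f_{\xi k}-(\ell-k)\nu. $$
\end{lem}

Take $\mu$, ${\cal I}$ and $\tilde{\Gamma}$ as above. The derivation $\sum u_{i}\partial_{i}$ of $\bK[u]$, in which $\partial_{i}$ acts on coefficients, takes $p+\sum u_{i}\partial_{i}p$ to $\sum u_{i}\partial_{i}p+2p_{2}$. Set
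$$ \delta=\sum u_{i}\partial_{i}-2\sum\tilde{\Gamma}^{i}\frac{\partial}{\partial u_{i}}. $$
By (\ref{p2}) and the chain rule, $\delta f_{jk}\equiv(k+1)f_{j,k+1}$ modulo ${\cal I}$. So $\delta f_{\xi k}-(k+1)f_{\xi,k+1}$ lies in ${\cal I}+(f_{1k},\dots,f_{ck})$, and has strength at most $K_{2}+c$. The operator $\delta^{i}$ lowers orders by at most $i\mu$. By the Leibniz rule it multiplies strength by at most $i+1$. Applying $\delta^{\ell-k}$ to $f_{\xi k}$ and letting $\mu\rightarrow\nu$ proves the Lemma.

\medskip

Write $f_{\bullet k}$ for the list of the $f_{jk}$ with $d_{j}\geq k$. Let ${\cal M}$ be a lattice of coefficient vectors on which $\ord_{cK_{1}}f_{\xi k}\geq0$. For each $\ell\geq k$, take the $\xi\in{\cal M}$ which involve no equation of degree greater than $\ell$ and keep only their entries of degree $\ell$. These form a lattice ${\cal M}_{\ell}$. By Lemma 4 and the definition of $t$,
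\begin{equation}\label{Ml} \ord\xi\geq-\ell t-(\ell-2)\nu\qquad\mbox{for all }\xi\in{\cal M}_{\ell}. \end{equation}
Since $\ord\det{\cal M}=\sum\ord\det{\cal M}_{\ell}$, we conclude that
\begin{equation}\label{Lam} \Lambda_{K_{1}}(f_{\bullet k})\leq\sum_{d_{j}\geq k}\big(d_{j}t+(d_{j}-2)\nu\big). \end{equation}

The loss involving $\nu$ will be recovered by taking $\kappa>0$. Suppose that, for some $\mu$,
\begin{equation}\label{big} \ord_{K_{1}}(\Gamma^{\lambda}+f_{\xi2})\leq-\mu\qquad\mbox{for all }\xi\mbox{ and all primitive }\lambda\in\cO^{\kappa}. \end{equation}
If $\ord_{K_{1}}(\Gamma^{\lambda}+f_{\xi2})\geq0$ on a lattice in $\bK^{\kappa}\oplus\bK^{c}$, then its projection to $\bK^{\kappa}$ consists of vectors of order at least $\mu$. Splitting its determinant accordingly, we see that the quadratic members of a $\kappa$-system satisfy
$$ \Lambda_{K}(\Phi_{2})\leq\Lambda_{K_{1}}(f_{\bullet2})-\kappa\mu. $$
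Insert this and (\ref{Lam}) in (\ref{main}), using $\sum_{k=2}^{d_{j}}\frac{1}{k(k-1)}=1-\frac{1}{d_{j}}$. Dropping the last term of (\ref{main}) gives
\begin{equation}\label{e1} (n+1)S-A\leq et+e\nu-\kappa\mu/2. \end{equation}
Keeping that term, in the case $\mu=0$, gives
\begin{equation}\label{e2} (n+1)S-A\leq et+e\nu-\frac{\sum d_{j}t-\Lambda_{0}(\Phi_{2})}{2(c+\kappa)}. \end{equation}
When $\kappa=0$ the condition (\ref{big}) is vacuous.

\begin{prop}
We have $(n+1)S-A\leq et-\nu$.
\end{prop}

If $\nu=0$ this is (\ref{e1}) with $\kappa=0$. Otherwise take a rational number $\mu\in(0,\nu)$. It suffices to show that (\ref{big}) holds for $\kappa=\kappa_{0}$ after a linear change of the variables $u$, since we can then let $\mu\rightarrow\nu$ in (\ref{e1}).

Suppose not, and apply this failure to generic vectors $\lambda_{1},\dots,\lambda_{\kappa_{0}}$. After renumbering them we obtain an identity
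$$ \Gamma^{\lambda_{1}}+\sum_{l>1}a_{l}\Gamma^{\lambda_{l}}+f_{\xi2}=\sum_{k\leq K_{1}}G_{k}H_{k}+[-\mu] $$
with linear forms $G_{k},H_{k}$. Differentiate with respect to the $i$-th entry of $\lambda_{1}$. We find that $\Gamma^{i}\equiv[-\mu]$ modulo the ideal generated by the $G_{k}$, $H_{k}$, $\Gamma^{\lambda_{l}}$ and $f_{j2}$. This holds for every $i$ with the same ideal, which has at most $K_{2}$ generators. That contradicts $\mu<\nu$.

\medskip

{\bf Discussion} Proposition 3 and (\ref{tA}) give (\ref{goal}) with $n-K_{4}$ in place of $r=n+1-e$. The difference cannot be ignored. For a smooth $X$ with equations $F_{j}=x_{0}^{d_{j}-1}y_{j}+G_{j}(z,y)$, where the $G_{j}$ are general, the blow-up of $[1:0:0]$ has $A=n$ and $(n+1)S-A=e$. The next section shows that, when $d\geq3$, a divisor violating (\ref{goal}) would have to resemble this example so closely that it could not do so.

\section{Proofs of Theorems 1 and 2}

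\subsection{Intersections of quadrics}

Suppose that $d=2$, so $e=c\geq2$. The number $\Lambda_{K}(f_{\bullet2})$ is finite by (\ref{Lam}). Given $\varepsilon>0$, apply Proposition 2 to a $0$-system which nearly attains it. We obtain rational numbers $s_{j}\geq\ord\phi_{j}$ such that $\phi_{j}$ is the sum of $[s_{j}]$ and a form of strength at most $K$, and
$$ (n+1)S-A\leq\frac{1}{2}\sum s_{j}-\frac{H}{2}+\varepsilon,\qquad H=\max_{j}\,(s_{j}-\ord\phi_{j}). $$
The forms of small strength all vanish on a direct summand $B'\subset B$ of corank at most $cK$. So each $\phi_{j}$ has order at least $s_{j}$ on $B^{\flat}=B'+\tau^{H}B$. In this subsection let $v_{i},\rho_{i}$ be defined as in (\ref{rho}) but for $B^{\flat}$. Then $A^{\flat}=\sum\rho_{i}\leq A+cKH$.

Diagonalise the lattice spanned by the $\tau^{-s_{j}}\phi_{j}$ against that spanned by the $f_{j2}$. After changing the equations by an element of $GL_{c}(\cO)$, we may assume that $f_{j2}$ has order at least $2t_{j}$ on $B^{\flat}$, where $t_{1}\leq\dots\leq t_{c}$ and $2\sum t_{j}=\sum s_{j}$.

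Let $k\leq l$. If $\rho_{k}+\rho_{l}<2t_{j}$, then $\bar{F}_{j}$ and its derivatives along $\bar{p},\bar{v}_{1},\dots,\bar{v}_{l}$ vanish on the $k$-plane spanned by $\bar{p},\bar{v}_{1},\dots,\bar{v}_{k}$. If $\rho_{k}<t_{1}$ this plane lies in $\bar{X}$. Apply Lemma 3 to the intersection of the plane with $\bar{X}$, taking $I=\{1,\dots,c\}$ or $I=\{c\}$. We find that
\begin{enumerate}
\item $\rho_{k}+\rho_{l}\geq2t_{1}$ if $k+l\geq n+1$;
\item $\rho_{k}+\rho_{l}\geq2t_{c}$ if $k+l\geq n+2c-1$;
\item $\rho_{k}+\rho_{l}\geq2t_{c}$ if $k+l\geq n+c$ and $\rho_{k}<t_{1}$.
\end{enumerate}
By item 1, $nt_{1}\leq A^{\flat}$ and at most $n/2$ of the $\rho_{i}$ are less than $t_{1}$. Delete from the sequence $\rho_{i}$ the first $c-1$ terms which are at least $t_{1}$. By items 2 and 3 the remaining sequence satisfies $\rho'_{k}+\rho'_{l}\geq2t_{c}$ whenever $k+l=n+1$. Hence
$$ (n-2c+2)\,t_{c}+(c-1)\,t_{1}\leq A^{\flat}. $$
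For $n\geq c^{2}$ these two bounds give
$$ \sum t_{j}\leq t_{1}+(c-1)t_{c}\leq\theta A^{\flat},\qquad\theta=\frac{1}{n}\Big(c+\frac{(c-1)^{2}}{n-2c+2}\Big)<\frac{c}{r}. $$
Since $n$ is large, $\theta cK\leq1/2$. So $(n+1)S-A\leq\theta A+\varepsilon$, and letting $\varepsilon\rightarrow0$ proves (\ref{goal}).

\subsection{Equations of higher degree}

Now let $d\geq3$ and suppose that (\ref{goal}) fails. Proposition 3 gives
\begin{equation}\label{Art} A\leq rt=nt-(e-1)t. \end{equation}
In particular $t>0$. From here on, implied constants are bounded by fixed powers of $e$. The letter $\eta$ denotes a positive rational number of size $O(t/n)$, which may increase from one occurrence to the next. We reach a contradiction in six steps.

\medskip

{\bf Step 1} By (\ref{tA}) we have $(n+1)S-A\geq eA/n\geq et-\eta$. So $\nu\leq\eta$ by Proposition 3. Then (\ref{e2}) shows that
\begin{equation}\label{L0} \Lambda_{0}(\Phi_{2})\geq\sum d_{j}t-\eta \end{equation}
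whenever (\ref{big}) holds with $\mu=0$. Take $\kappa=0$ and compare with (\ref{Lam}). Both $\Lambda_{0}(f_{\bullet2})$ and $\Lambda_{K_{1}}(f_{\bullet2})$ lie within $\eta$ of $\sum d_{j}t$. Consider the lattice ${\cal M}=\{\xi:\ord f_{\xi2}\geq0\}$, whose determinant has order $-\Lambda_{0}(f_{\bullet2})$. We draw two conclusions.
\begin{itemize}
\item[(i)] For all $\xi$ we have $\ord_{K_{1}}f_{\xi2}\leq\ord f_{\xi2}+\eta$. To see this, extend a multiple of $\xi$ to a basis of ${\cal M}$.
\item[(ii)] For each $j$ there is a $\xi$ with $\ord f_{\xi2}\geq d_{j}t-\eta$, such that $\xi_{j}=1$ and all other non-zero entries belong to equations of degree less than $d_{j}$. Indeed, (\ref{Ml}) and the value of $\ord\det{\cal M}$ force all elementary divisors of ${\cal M}_{\ell}$ to have order within $\eta$ of $-\ell t$.
\end{itemize}

{\bf Step 2} We show that each $\Gamma^{i}$ has the form $f_{\xi2}+[-\eta]$.

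Let $\lambda$ be primitive, and make a linear change so that $\Gamma^{\lambda}=\Gamma^{1}$. There is an integral quadratic form $q$ such that $\ord_{K_{1}}(\Gamma^{1}+q+f_{\xi2})\leq0$ for all $\xi$. For otherwise we could take $q$ generic and differentiate with respect to its coefficients, as in Proposition 3. It would follow that, over the residue field, the quadratic forms on a subspace of codimension at most $2K_{1}$ span a space of dimension at most $c$. This is false for large $n$.

After substituting $u_{1}+q(u)$ for $u_{1}$ we can therefore apply (\ref{L0}) with $\kappa=1$. The number $\Lambda_{0}(\Phi_{2})$ is the sum of two terms. One is $\Lambda_{0}$ of the restrictions of the $f_{j2}$, which is at most $\sum d_{j}t+\eta$. The other is the largest order of a restriction of $\Gamma^{1}+q+f_{\xi2}$, which must then be at least $-\eta$. So for every primitive $\lambda$ there are a vector $\xi$ and a linear form $G_{\lambda}$ with
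$$ \Gamma^{\lambda}=f_{\xi2}+(\lambda\cdot u)\,G_{\lambda}+[-\eta]. $$

There is one $\lambda$ for which we can take $G_{\lambda}=0$. Let $x$ be a non-constant entry of $p$. Its second derivatives have order at least that of its gradient $(\partial_{i}x)$. By (\ref{p2}), a primitive multiple of this gradient has the required property. Choose the variables so that this $\lambda$ corresponds to $u_{1}$.

For $i>1$ let $G,G_{\pm}$ be the linear forms associated with $u_{i}$ and $u_{i}\pm u_{1}$. Then $u_{i}G-(u_{i}\pm u_{1})G_{\pm}$ has the form $f_{\xi2}+[-\eta]$. It has strength at most $2$, so by (i) its order is at least $-\eta$. Thus $G$ has order at least $-\eta$ on both hyperplanes $u_{i}=\mp u_{1}$, and hence everywhere. This proves the assertion.

\medskip

{\bf Step 3} Let $q_{1},\dots,q_{c}$ be the forms $f_{\xi2}$ corresponding to a basis of ${\cal M}$. Write $q_{l}(j,k)=\partial^{2}q_{l}/\partial u_{j}\partial u_{k}$, in the original variables. By Step 2 and (\ref{p2}) there are vectors $N_{l}$ such that
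$$ \partial_{j}\partial_{k}p\equiv\sum_{l}q_{l}(j,k)N_{l}\pmod{\tau^{-\eta}B}, $$
and $\cL=B+\sum\cO N_{l}$ is a lattice in $\{x_{0}=0\}$. We claim that $\partial_{i}\cL\subset\tau^{-\eta}\cL$.

This is clear on $B$. Differentiating once more, the symmetry of third derivatives gives
$$ \sum_{l}q_{l}(j,k)\,\partial_{i}N_{l}\equiv\sum_{l}q_{l}(i,k)\,\partial_{j}N_{l}\pmod{\tau^{-\eta}\cL}. $$
Fix $i$, and let $u\in\cO^{n}$ satisfy the $c$ equations $\sum_{k}q_{l}(i,k)u_{k}=0$. Contracting with $u_{j}u_{k}$ shows that $\sum q_{l}(u)\partial_{i}N_{l}\in\tau^{-\eta}\cL$. By (i), every primitive combination of the $q_{l}$ has order at most $\eta$ on the module of such $u$. So the vectors $(q_{1}(u),\dots,q_{c}(u))$ generate a module containing $\tau^{\eta}\cO^{c}$, and the claim follows.

Take affine co-ordinates $(z,y)$ centred at $p$ and dual to $\partial_{i}p,N_{l}$. By the claim, the terms of $p(u)-p$ of degree at most $d$ have coefficients in $\tau^{-\eta}\cL$. We can solve for $u=u(z)$ and write $X$ formally as a graph $y=\psi(z)$. The series $\psi$ begins in degree $2$, and the terms of $u(z)$ and $\psi(z)$ of degree at most $d$ have order at least $-\eta$.

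For $\xi\in\bK^{c}$, the covector $\sum\xi_{j}\,dF_{j}(p)$ vanishes on $B$ and takes $p_{2}$ to $-f_{\xi2}$. So it has order at least $\ord f_{\xi2}$ on $\cL$. By the claim, its Taylor coefficients up to degree $d$ have order at least $\ord f_{\xi2}-\eta$ on $\cL$. Now
$$ F_{j}(z,0)\equiv-\sum_{l}\psi_{l}(z)\,\frac{\partial F_{j}}{\partial y_{l}}(z,\psi(z))\pmod{(\psi_{1},\dots,\psi_{c})^{2}}. $$
Multiplying by the Taylor series of $\xi_{j}$ and summing, we obtain, in degrees at most $d$,
\begin{equation}\label{graph} \sum_{j,k}\xi_{j}(u(z))\,f_{jk}(z)\equiv[\ord f_{\xi2}-\eta]\pmod{(\psi_{1},\dots,\psi_{c})^{2}}. \end{equation}

{\bf Step 4} Put $\sigma_{i}=\rho_{i}-t\geq-t$, with positive and negative parts $\sigma_{i}^{\pm}$. We show that
\begin{equation}\label{l1} \sum|\sigma_{i}|=O(t). \end{equation}
By (ii) and Lemma 4, $\ord_{K_{3}}f_{cd}\geq dt-\eta$. Lemma 2 then gives $(d-1)\sigma_{k}+\sigma_{l}\geq-\eta$ for $k+l=n+K_{4}$. Since $d\geq3$, it follows that $2\sigma_{k}^{-}\leq\sigma_{l}^{+}+\eta$. Summing,
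$$ 2\sum\sigma_{i}^{-}\leq\sum\sigma_{i}^{+}+n\eta+2K_{4}t. $$
But $\sum\sigma_{i}^{+}\leq\sum\sigma_{i}^{-}$ by (\ref{Art}), and (\ref{l1}) follows. As the sequence is monotone,
\begin{equation}\label{mono} -O(t/i)\leq\sigma_{i}\leq O\big(t/(n+1-i)\big). \end{equation}

{\bf Step 5} We now sharpen (\ref{crude}), at the cost of a small error:
\begin{equation}\label{sharp} \sigma_{k}+\sigma_{l}\geq-\eta\qquad\mbox{if }k+l\geq n+e-1. \end{equation}
Take $k\leq l$, and suppose that $2t-\rho_{k}-\rho_{l}$ exceeds a large multiple of all the errors $\eta$ appearing below. Then so do $t-\rho_{k}$ and $\ell t-(\ell-1)\rho_{k}-\rho_{l}$ for $\ell\geq2$.

Let $\Pi$ be the $k$-plane spanned by $\bar{p},\bar{v}_{1},\dots,\bar{v}_{k}$. We will find a set $I$ and a subvariety of $\Pi$ of codimension at most $g$, with
$$ g+2(c-|I|)\leq e-2, $$
on which the $\bar{F}_{j}$, $j\in I$, vanish together with their derivatives along $\bar{p},\bar{v}_{1},\dots,\bar{v}_{l}$. Cutting by the other $c-|I|$ equations and applying Lemma 3 then gives $k+l\leq n+e-2$, which proves (\ref{sharp}). Since $F_{j}(x_{0}p+z)=\sum x_{0}^{d_{j}-m}f_{jm}(z)$, Euler's identity shows that we need only check the derivatives of the $f_{jm}$ along $v_{1},\dots,v_{l}$. There are three cases.

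\medskip

{\it Case 1: $d_{1}=2$ and the multidegree is not $(2,3,\dots,3)$.} Let $I$ be the set of quadrics and $g=0$. For $j\in I$ we have $\ord f_{j2}\geq2t-\eta$ by (ii), which gives the required vanishing. Either $|I|\geq2$ or $d\geq4$, so $2(c-|I|)\leq e-2$.

\medskip

{\it Case 2: $d_{1}\geq3$.} Let $I=\{1\}$ and $g=c(d_{1}-3)$. Then $g+2(c-1)=c(d_{1}-1)-2\leq e-2$. Let ${\cal J}$ be generated by the $g$ homogeneous components of the $\psi_{i}$ of degrees $2,\dots,d_{1}-2$. By (ii) and (\ref{graph}), each $f_{1m}$ is congruent to $[d_{1}t-\eta]$ modulo ${\cal J}^{2}$. So at a zero of ${\cal J}$ in $\cO v_{1}+\dots+\cO v_{k}$, its derivatives along $v_{1},\dots,v_{l}$ have order at least
$$ d_{1}t-\eta-(d_{1}-1)\rho_{k}-\rho_{l}>0. $$
We take the cone with vertex $p$ over these zeros and reduce it to the residue field. Reduction preserves the dimension of a projective variety.

\medskip

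{\it Case 3: the multidegree is $(2,3,\dots,3)$.} Let $I=\{1,2\}$ and $g=0$. Then $2(c-2)\leq e-2$, since $e=2c-1$. The quadric $F_{1}$ is treated as in Case 1. For $F_{2}$, (ii) and (\ref{graph}) give a scalar $a$ and a linear form $G$ with
$$ f_{22}=af_{12}+[3t-\eta],\qquad f_{23}=Gf_{12}+[3t-\eta]. $$
We have to bound $a$ and $G$. By Lemma 2 with $L=\lfloor n/10\rfloor$, and (\ref{mono}),
$$ \ord_{L}f_{12}\leq2\rho_{\lceil3n/4\rceil}\leq2t+\eta. $$
So there is a vector $y\in B$, in the span of the $v_{i}$ with $i>L$, such that $\ord f_{12}(y)\leq2t+\eta$. By (\ref{mono}) again, $y\in\tau^{t'}T$ for some $t'\geq t-\eta$. The forms $f_{22},f_{23}$ are integral on $T$. Evaluating them at $y$ gives $\ord a\geq-\eta$ and $\ord G(y)\geq t-\eta$. Differentiating $f_{23}$ at $y$ along $\tau^{\rho_{i}}v_{i}$ then gives
$$ \ord G(v_{i})\geq\min(0,t-\rho_{i})-\eta. $$
It follows that on $\cO v_{1}+\dots+\cO v_{k}$ the derivatives of $f_{22}$ and $f_{23}$ along $v_{1},\dots,v_{l}$ have order at least
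$$ \min(2t-\rho_{k}-\rho_{l},\;3t-2\rho_{k}-\rho_{l})-\eta>0, $$
as required.

\medskip

{\bf Step 6} Let $J=\lfloor\sqrt{n}\rfloor$. We divide the terms of $A-nt=\sum\sigma_{i}$ into four groups.
\begin{itemize}
\item The first $e-2$ terms contribute at least $-(e-2)t$.
\item The terms with $e-1\leq k\leq J$ are paired with those of index $n+e-1-k$. By (\ref{sharp}) they contribute at least $-J\eta$.
\item The terms with $J+K_{4}-e+2\leq k\leq n+e-2-J$ are paired among themselves by $k\mapsto n+K_{4}-k$. By (\ref{crude}) their sum is non-negative.
\item Fewer than $K_{4}$ terms remain, all of index greater than $J$. By (\ref{mono}) they contribute at least $-O(t/J)$.
\end{itemize}
Hence
$$ A-nt\geq-(e-2)t-O(t/\sqrt{n}). $$
This contradicts (\ref{Art}) once $n$ exceeds a fixed power of $e$.

So (\ref{goal}) holds for every $E$, and $X$ is K-stable. By \cite{CDS} it admits a K\"ahler-Einstein metric. This proves Theorem 1.

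\subsection{Varieties of small degree: Proof of Theorem 2}

Linear spaces and quadrics have homogeneous K\"ahler-Einstein metrics, so suppose that $D\geq3$. We may assume that the variety $X$ spans $\bP^{n+c}$, and then $c\leq D-1$. Bertram, Ein and Lazarsfeld \cite{BEL} proved that a smooth variety of degree $D$ and codimension $c$ in $\bP^{n+c}$ is a complete intersection if $D\leq(n+c)/2c$. This applies when $n\geq D^{3}$. We then have $2\leq e\leq\prod d_{j}-1=D-1$. So Theorem 2 follows from Theorem 1, with the larger of $3$ and the constant there.

\end{document}
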